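\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\ck}{\mathcal K}
\newcommand{\cn}{\mathcal N}
\newcommand{\cp}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ct}{\mathcal T}
\newcommand{\cz}{\mathcal Z}
\newcommand{\bL}{\mathbf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\s}{\mathfrak s}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
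\newcommand{\vp}{\varphi}
\newcommand{\si}{\sigma}

\begin{document}

\title{On the non-linear Skorohod heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of $\partial_tu=\Delta u+F(x,u)\,\xi$ on $\R^d$, where the Gaussian noise $\xi$ is correlated in time and the product is a Skorohod integral. The coefficient $F$ is any smooth function that is bounded together with its derivatives, and the covariance is any non-negative measure in the subcritical range. For a fractional sheet with indices $H_0,\dots,H_d\ge\frac12$, the condition reads $2H_0+H_1+\dots+H_d>d$. It is already necessary when $F\equiv1$.

The equation is viewed as a conservation law on Wiener space. We show that its viscous approximations converge, without renormalization, to a limit that does not depend on the approximation. The proof combines an $L^1$-contraction with an expansion of arbitrary order.
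\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}

When the noise is not white in time, the equation
\begin{equation}\label{eq}
\partial_tu=\Delta u+F(x,u)\,\xi\ ,\qquad u(0,\cdot)=\psi\ ,\qquad t\in[0,T],\ x\in\R^d ,
\end{equation}
has two standard interpretations. The first is pathwise, and relies on regularity structures \cite{Ha} or paracontrolled calculus \cite{GIP}. In this way Deya \cite{De} obtained local solutions when $d=1$ and $\xi$ is the derivative of a fractional sheet with $2H_0+H_1>\frac53$, where $H_0$ is the time index; see \cite{De2} for a rougher regime. Pathwise solutions are now known to be global on the torus throughout the subcritical range \cite{ES,SS}. For the whole plane, see \cite{SZZ}.

The second interpretation replaces the It\^o integral with the Skorohod integral. It keeps the stochastic term centred, and it is the usual one in the study of the parabolic Anderson model with time-correlated noise \cite{HN,HHNT,BC,QRV}. These works treat affine $F$, for which the solution has an explicit chaos expansion or Feynman--Kac representation. In \cite[Section 1.2, point (4)]{De}, Deya asks how the pathwise solution compares with a mild Skorohod solution of the non-linear equation, and observes that the latter has hardly been studied. To our knowledge, even its existence has remained open for general non-linear $F$.

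The obstacle is well known. The second moment of a Skorohod integral involves the Malliavin derivative of the integrand, so Picard's iteration loses one derivative at each step. Even for ordinary differential equations, the approaches based on Girsanov transformations or on characteristics \cite{Bu,Hu} are limited to special coefficients or are local in nature. Our aim is to solve \eqref{eq} globally, down to the roughness at which the additive equation ceases to have a solution.

\smallskip

Set $z=(t,x)$ and $|z|_\s=|t|^{1/2}+|x|$, and let $B_r(z)$ be the corresponding balls. The noise is a centred Gaussian family with
\[
\E[\xi(\vp)^2]=\|\vp\|_\ga^2:=\iint\vp(z)\vp(z+z')\,dz\,\ga(dz')=\int|\widehat\vp|^2\,d\mu\ ,
\]
where $\ga$ is a non-negative and non-negative definite tempered measure on $\R^{1+d}$, with spectral measure $\mu$. We assume that, for some $\ka\in(0,1)$,
\begin{equation}\label{H}
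\ga(B_r(0))\le C\,r^{d-2+2\ka}\ ,\qquad 0<r\le1 .
\end{equation}
When $d=1$ this always holds, with $\ka=\frac12$. For the fractional sheet with indices $H_i\in[\frac12,1)$, one has $\mu(d\lambda,d\zeta)=c\,|\lambda|^{1-2H_0}\prod_i|\zeta_i|^{1-2H_i}d\lambda\,d\zeta$, and \eqref{H} holds for some $\ka>0$ if and only if
\begin{equation}\label{sheet}
2H_0+H_1+\dots+H_d>d\ .
\end{equation}
Let $G$ be the heat kernel, $G_t$ its semigroup, and $\delta$ the Skorohod integral. We write $F(u)$ for $F(x,u)$, and $F'$ for $\partial_uF$.

\begin{definition}
A \emph{mild Skorohod solution} of \eqref{eq} is a measurable field $u$, bounded in $L^2(\Omega)$, such that for every $z=(t,x)$ the integrand below is in the domain of $\delta$ and
\begin{equation}\label{mild}
u(z)=G_t\psi(x)+\delta\big(\1_{[0,t]}\,G(z-\cdot)\,F(u(\cdot))\big)\ .
\end{equation}
\end{definition}

We approximate the noise in one of two ways. Either $\xi^n=\rho_n*\xi$, where $\rho_n(t,x)=2^{n(d+2)}\rho(4^nt,2^nx)$ for a probability density $\rho\in C_c^\infty$. Or, for a fractional sheet, $\xi^n$ is the restriction of $\xi$ to the frequencies in $[-4^n,4^n]\times[-2^n,2^n]^d$, as in \cite{De}. In both cases $\xi^n(z)=\xi(h^n_z)$ for some vector $h^n_z$. Let $D$ be the Malliavin derivative and $\bL=-\delta D$ the Ornstein--Uhlenbeck generator. For $\nu>0$, the equation
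\begin{equation}\label{approx}
\partial_tu=\Delta u+\nu\,\bL u+\delta\big(F(u)\,h^n_z\big)\ ,\qquad u(0,\cdot)=\psi\ ,
\end{equation}
has a unique smooth solution $u^{n,\nu}$ (Lemma \ref{lem:exist}).

\begin{theorem}\label{main}
Assume \eqref{H}, and let $F\in C_b^\infty(\R^d\times\R)$, $\psi\in C_b^\infty(\R^d)$ and $T>0$.

\smallskip\noindent
$(i)$ There is a random field $u$ such that, for all $p<\infty$ and all $\nu_n\in(0,2^{-5n}]$,
\[
\sup_{z\in[0,T]\times\R^d}\E\,|u^{n,\nu_n}(z)-u(z)|^p\longrightarrow0\ .
\]
It depends neither on $(\nu_n)$ nor on the choice of the approximation $\xi^n$.

\smallskip\noindent
$(ii)$ The field $u$ is a mild Skorohod solution of \eqref{eq}. It is adapted to $\xi$, and bounded in every $L^p(\Omega)$.

\smallskip\noindent
$(iii)$ If $\bar u$ corresponds to the initial condition $\bar\psi$, then $\E\,(u-\bar u)_+(t,\cdot)\le G_t(\psi-\bar\psi)_+$. The solution map extends to $\psi\in L^\infty(\R^d)$, and $(ii)$ remains true for such data.

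\smallskip\noindent
$(iv)$ If $\xi$ is white in time, $u$ is the It\^o solution. In general, any mild Skorohod solution that is bounded in all the Malliavin--Sobolev spaces $\mathbb D^{l,p}$ coincides with $u$.
\end{theorem}

\begin{remark}
Condition \eqref{H} is essentially necessary. For $F\equiv1$, a solution exists only if $\|\1_{[0,t]}G\|_\ga<\infty$. Now $G\gtrsim r^{-d}$ on a ball of radius $cr$ centred at $(r^2,0)$, and these balls are disjoint for dyadic $r$. So finiteness forces $\sum_rr^{2-d}\ga(B_{cr}(0))<\infty$. For fractional sheets this is exactly \eqref{sheet}.
\end{remark}

\begin{remark}\label{rk:nonuniq}
Uniqueness fails among \emph{all} mild Skorohod solutions, so a selection principle such as $(i)$ is needed. Let $\xi\equiv g$ be a single standard Gaussian variable, $F(u)=\cos u-1$ and $\psi=0$. For small $q>0$, set $p(y)=\arccos(1-qe^{y^2/2})$ and define $\beta(t)\le1$ by $\int_0^{\beta(t)}p(y)e^{-y^2/2}dy=qt$. Then $u(t)=-\operatorname{sgn}(g)\,p(g)\1_{\{|g|<\beta(t)\}}$ satisfies
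\[
\tfrac{d}{dt}\E[u(t)f(g)]=-\tfrac{q}{\sqrt{2\pi}}\big(f(\beta(t))-f(-\beta(t))\big)=\E[F(u(t))f'(g)]
\]
for every test function $f$. It is therefore a mild solution, and so is $0$.
\end{remark}

The proof has three steps.

\smallskip
$(1)$ Since $\delta$ is a divergence, \eqref{approx} is a viscous conservation law in the variable $\omega$. The $L^1$ theory of Kru\v zkov \cite{Kr} and Kuznetsov \cite{Ku} applies to it, and loses no derivative. It controls $Du$ in $L^1(\Omega)$, but it does not see the oscillations of the noise, so that its bounds diverge with $n$. (Linear transport equations on Wiener space are studied in \cite{AF}.)

\smallskip
$(2)$ Picard's iteration does see these oscillations, and the loss of derivatives is harmless for finitely many steps around a \emph{deterministic} background. We construct such an expansion $\cz$, and show that its estimates survive the substitution of a rough random background. Expanding around a scale-dependent background is an idea from \cite{GIP,Du}.

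\smallskip
$(3)$ We write $u=v+\cz\{b\}$, where $b$ is a regularization of $v$. The expansion absorbs the divergent part of $Du$, and the $L^1$ theory controls the rest. Inserting the same $v$ and $b$ in the expansion of a finer noise gives an approximate solution of the finer equation. The $L^1$-contraction then yields a Cauchy estimate.

\smallskip
Section \ref{sec:reg} contains step $(1)$, and Section \ref{sec:exp} steps $(2)$ and $(3)$. The limit is identified in Section \ref{sec:id}. Deterministic kernel estimates are proved in the appendix.

\subsection{Further work}
\textbf{(1)} We use the positivity of $\ga$. Indices $H_i<\frac12$, some of which are allowed in \cite{De}, are not covered.

\smallskip\noindent
\textbf{(2)} We also use the boundedness and smoothness of $F$. Merely Lipschitz coefficients are left open.

\smallskip\noindent
\textbf{(3)} The solution is selected by approximation. We do not have an intrinsic entropy condition for the limit equation.

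\smallskip\noindent
\textbf{(4)} Theorem \ref{main} provides the Skorohod solution that was missing from the question of \cite{De}. For $H_0=\frac12$ it agrees with the pathwise solution constructed there, as both are the It\^o solution. We claim no such identity for $H_0>\frac12$, where the two interpretations differ already in the linear case \cite{HN}.

\subsection{Wiener space and cut-offs}\label{subsec:not}
It is convenient to couple all approximations on a larger space. Let $\ch$ be the real Hilbert space of functions $k\in L^2(\mu(d\eta)\otimes\1_{[0,1]}ds)$ with $k(-\eta,s)=\overline{k(\eta,s)}$, and let $W$ be an isonormal process on $\ch$. Set $\iota(\vp)(\eta,s)=\widehat\vp(\eta)$ and $\xi(\vp)=W(\iota(\vp))$.

A \emph{cut-off} is an even function $m:\R^{1+d}\to[0,1]$. Let $\Pi_m$ be the multiplication by $\1_{\{s\le m(\eta)\}}$, and set
\[
h_z(\eta,s)=e^{-\imath\eta\cdot z}\1_{\{s\le m(\eta)\}}\ ,\qquad\xi_m(z)=W(h_z)\ ,\qquad\ga_m(z-z')=\langle h_z,h_{z'}\rangle\ .
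\]
Thus $\xi_m$ has spectral measure $m\mu$, and $\int\vp(z)h_z\,dz=\Pi_m\iota(\vp)$.

Throughout, $N=2^n$. We write $A\prec B$ if $A\le C_\theta N^\theta B$ for every $\theta>0$. Implicit constants may depend on the data and on the exponents involved, but never on $N$ or on space-time points.

\begin{definition}
A cut-off $m$ is \emph{admissible at level $N$} if, for all $j\ge0$ and $r\le1$,
\begin{gather*}
1-m(\lambda,\zeta)\lesssim N^{-4}\lambda^2+N^{-2}|\zeta|^2\ ,\qquad m(\eta)\lesssim_j(1+|\eta|_\s/N)^{-j}\ ,\\
\sup_z\int_{B_r(z)}|\ga_m|\prec r^{d-2+2\ka}\ .
\end{gather*}
\end{definition}

Set $\bar m_N(\lambda,\zeta)=\exp(-N^{-4}\lambda^2-N^{-2}|\zeta|^2)$. For $a\ge1$, let $G^a(t,x)=G(at,x)$ if $t>0$ and $0$ otherwise. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:ker}
The cut-off $\bar m_N$, the cut-off $m$ for which $\xi_m$ has the law of $\xi^n$, and their product are admissible. For any admissible $m$, one has $\|h_z\|\lesssim N^2$ and $\|\nabla h_z\|\lesssim N^3$. Moreover, if all times and the interval $J$ stay in a bounded set,
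\begin{align}
\|G^a(z-\cdot)\1_J\|_\ga+\|G^a(\cdot-z)\1_J\|_\ga&\lesssim|J|^{\ka/2}\ ,\label{K1}\\
\big\|\,|G(z-\cdot)-G(z'-\cdot)|\,\1_J\big\|_\ga&\lesssim|z-z'|_\s^\ka\ ,\label{K2}\\
\|G^a(z-\cdot)\,G^a(\cdot-z')\,\1_J\|_\ga&\lesssim|J|^{\ka/2}\,G^{2a}(z-z')\ ,\label{K3}\\
\sup_{z_0\in\R^{1+d}}\int_s^T\!\!\int_{\R^d}G^a(z)\,|\ga_m(z_0-z)|\,dz&\prec s^{\ka-1}\ .\label{K4}
\end{align}
\end{lemma}

We use the following standard facts, for which we refer to \cite[Chapter 1]{Nu}. With $D_kX=\langle DX,k\rangle$,
\[
\delta(Xk)=XW(k)-D_kX\ ,\quad D_k\delta(V)=\langle V,k\rangle+\delta(D_kV)\ ,\quad D_k\bL=(\bL-1)D_k\ .
\]
For $1<p<\infty$, Meyer's inequalities give $\|\delta V\|_{\mathbb D^{l,p}}\lesssim\|V\|_{\mathbb D^{l+1,p}}$. Together with Mehler's formula they give, for bounded $s$,
\begin{equation}\label{OU}
\begin{gathered}
\|D^le^{s\bL}X\|_{L^p}\lesssim s^{-l/2}\|X\|_{L^p}\ ,\qquad\|e^{s\bL}\delta V\|_{\mathbb D^{l,p}}\lesssim s^{-1/2}\|V\|_{\mathbb D^{l,p}}\ ,\\
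\E|X-e^{s\bL}X|\lesssim\sqrt s\ \E\|DX\|\ .
\end{gathered}
\end{equation}
A random field is \emph{smooth} if it is $C_b^\infty$ in $z$ with values in every $\mathbb D^{l,p}$. We set $\|A(t)\|_p=\sup_x\|A(t,x)\|_{L^p(\Omega)}$, and $\|A\|_p=\sup_t\|A(t)\|_p$. Finally,
\[
\cl=\partial_t-\Delta\ ,\qquad\cl^+=\partial_t+\Delta\ ,\qquad\cl_\nu=\cl-\nu\bL\ ,\qquad\cn[w]=\cl_\nu w-\delta(F(w)h)\ .
\]
In an expression evaluated at the point $z$, the letter $h$ stands for $h_z$.

\section{Regularized equation}\label{sec:reg}

In this section, $m$ is admissible at level $N$ and $0<\nu\le1$.

\subsection{Setting and $L^1$ estimates}

\begin{lemma}\label{lem:exist}
There is a unique smooth field $u=u_m^\nu$ with $\cn[u]=0$ and $u(0)=\psi$. The joint law of $(u,\xi_m)$ depends on the noise only through its covariance $\ga_m$.
\end{lemma}

\begin{proof}
Consider the mild form
\begin{equation}\label{mildnu}
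u(t)=G_t\psi+\int_0^tG_{t-s}\,e^{\nu(t-s)\bL}\,\delta\big(F(u(s))h\big)\,ds\ .
\end{equation}
By \eqref{OU}, the $L^p$ norm of the integrand is Lipschitz in $u(s)$, with a constant of order $(t-s)^{-1/2}$. So Picard's iteration converges in every $L^p$, within the Gaussian space generated by $\xi_m$. A spatial or Malliavin derivative of the iterates obeys a linear Volterra inequality with the same kernel, whose source consists of products of lower derivatives. By induction on the order, all of them are bounded in every $L^p$. Time derivatives follow from the equation.
\end{proof}

\begin{lemma}\label{lem:kato}
If $w,a,r$ are smooth and $\cl_\nu w=\delta(awh)+r$ for $t\ge t_0$, then
\[
\E|w(t)|\le G_{t-t_0}\E|w(t_0)|+\int_{t_0}^tG_{t-s}\,\E|r(s)|\,ds\ .
\]
The same holds with $w_+$ in place of $|w|$.
\end{lemma}

\begin{proof}
Let $\phi(w)=\sqrt{w^2+\ep^2}$, or $\frac12(w+\sqrt{w^2+\ep^2})$. Integration by parts gives
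\[
\cl\,\E\phi(w)=-\E\big[\phi''(w)(|\nabla w|^2+\nu\|Dw\|^2)\big]+\E\big[w\phi''(w)\,a\,D_hw\big]+\E[\phi'(w)r]\ .
\]
The function $w\phi''(w)$ is bounded by $1$ and tends to $0$ pointwise as $\ep\to0$. Apply Duhamel's formula and dominated convergence.
\end{proof}

For smooth $w_1,w_2$, the difference $w=w_1-w_2$ satisfies the hypothesis with $r=\cn[w_1]-\cn[w_2]$. We refer to this case as the \emph{contraction property}.

\begin{corollary}
For every $k\in\ch$,
\begin{equation}\label{BV}
\E|D_ku(z)|\le\|F\|_\infty\int_0^t\!\!\int_{\R^d}G(z-z')\,|\langle h_{z'},k\rangle|\,dz'\ .
\end{equation}
Moreover, for every $p<\infty$,
\begin{equation}\label{crude}
\|Du\|_1\lesssim N^2\ ,\quad\|\nabla u\|_1\lesssim N^5\ ,\quad\|u\|_p\lesssim N^2\ ,\quad\|Du\|_2\lesssim\nu^{-3/2}N^4\ .
\end{equation}
\end{corollary}

\begin{proof}
We have
\begin{equation}\label{Du}
\cl_\nu D_ku=\delta\big(F'(u)\,D_ku\,h\big)+F(u)\langle h,k\rangle-\nu D_ku\ ,
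\end{equation}
and Lemma \ref{lem:kato} applied to $e^{\nu t}D_ku$ gives \eqref{BV}. Averaging \eqref{BV} over standard Gaussian vectors $k$ in finite-dimensional subspaces gives $\|Du\|_1\lesssim\|h\|$. The equation of $\nabla u$ has the source $\delta((\nabla_xF)(u)h+F(u)\nabla h)$, whose $L^1$ norm is $\lesssim N^3(1+\|Du\|_1)$. This gives the second bound.

For $\phi(u)=u^{2q}$ and $Q(u)=\int_0^u\phi''F$, we have
\[
\cl\,\E\phi(u)\le\E[D_hQ(u)]=\E[Q(u)\xi_m]\le\E\phi(u)+CN^{4q}\ ,
\]
which gives the third. Finally, $\|De^{s\bL}\delta V\|_{L^2}$ is bounded both by $s^{-1}\|V\|_{L^2}$ and by $s^{-1/2}\|V\|_{\mathbb D^{1,2}}$. Using the geometric mean in \eqref{mildnu} yields $\|Du\|_2\lesssim\nu^{-3/4}N^2(1+\|Du\|_2)^{1/2}$.
\end{proof}

\subsection{Vanishing viscosity}
The following is a Gaussian version of Kuznetsov's doubling of variables.

\begin{lemma}\label{lem:visc}
If $0<\nu'\le\nu\le N^{-4}$, then $\|u_m^\nu-u_m^{\nu'}\|_1\lesssim N^2\sqrt\nu$.
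\end{lemma}

\begin{proof}
Take an isonormal process on $\ch\otimes\R^2$, with divergence $\boldsymbol\delta$. Each unit vector $e\in\R^2$ defines a copy $W^e$ of $W$. If $f\perp e$ and $V$ is an $\ch$-valued function of $W^e$, then $\boldsymbol\delta(V\otimes f)$ is conditionally Gaussian, so
\begin{equation}\label{perp}
\E|\boldsymbol\delta(V\otimes f)|\le|f|\ \E\|V\|\ .
\end{equation}
Let $e,e'$ form the angle $\theta=\sqrt\nu$. Set $u=u_m^\nu(W^e)$, $u'=u_m^{\nu'}(W^{e'})$ and $w=u-u'$. With $aw=F(u)-F(u')$,
\[
\cl w=\boldsymbol\delta(awh\otimes e)+\boldsymbol\delta\big(F(u')h\otimes(e-e')\big)-\nu\,\boldsymbol\delta(Du\otimes e)+\nu'\boldsymbol\delta(Du'\otimes e')\ .
\]
We test against $\phi'(w)$ as in Lemma \ref{lem:kato}. The first term disappears in the limit. In the second, $e-e'=(\cos\theta-1)e'+f$ with $f\perp e'$ and $|f|\le\theta$. By \eqref{crude} and \eqref{perp}, its $L^1$ norm is $\lesssim\theta^2N^4+\theta N^2$.

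In the third, write $e=f_1+f_2$ with $f_1\perp e$ and $f_2\perp e'$. Then $|f_1|\le1/\theta$ and $f_2\cdot e=1$. The part containing $f_1$ is $\lesssim\nu N^2/\theta$ in $L^1$. The part containing $f_2$ contributes $-\nu\,\E[\phi''(w)\|Du\|^2]\le0$. The fourth term is symmetric.

Hence $\|u-u'\|_1\lesssim N^2\sqrt\nu$. With the same angle, the same bound holds for $u_m^{\nu'}(W^e)-u_m^{\nu'}(W^{e'})$. Conclude by the triangle inequality.
\end{proof}

\subsection{Integration}
Fix an interval $I=[t_0,t_0+\tau]\subset[0,T]$ with $\tau\le1$. For a field $A$ on $I\times\R^d$, set
\[
\ck A(z)=\delta\big(\Pi_m\iota(\1_I\,G(z-\cdot)A)\big)\ .
\]
For smooth $A$, one has $\cl\ck A=\delta(Ah)$ and $\ck A(t_0)=0$. Let $|A|_{l,p}=\sup_z\|A(z)\|_{\mathbb D^{l,p}}$, and let $[A]_{l,p}$ be the corresponding $\ka$-H\"older seminorm for $|\cdot|_\s$. As $\ga\ge0$ and $\Pi_m$ is a contraction, the inequalities of Meyer and Minkowski give, for $p\ge2$,
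\begin{equation}\label{Meyer}
\|\delta(\Pi_m\iota(\vp))\|_{\mathbb D^{l,p}}\lesssim\big\|\,\|\vp(\cdot)\|_{\mathbb D^{l+1,p}}\big\|_\ga\ .
\end{equation}

\begin{lemma}\label{lem:K}
Let $\ck'$ correspond to an admissible cut-off $m'\le m$. Then
\begin{gather*}
|\ck A|_{l,p}\lesssim\tau^{\ka/2}|A|_{l+1,p}\ ,\qquad[\ck A]_{l,p}\lesssim|A|_{l+1,p}\ ,\\
|(\ck-\ck')A|_{l,p}\lesssim N^{-\ka}\big(|A|_{l+1,p}+[A]_{l+1,p}\big)\ .
\end{gather*}
These bounds also hold for $m\equiv1$.
\end{lemma}

\begin{proof}
The first two follow from \eqref{Meyer}, \eqref{K1} and \eqref{K2}. For the third, admissibility bounds $1-m'(\eta)$ by a constant times the average of $|1-e^{\imath\eta\cdot y}|^2$ over $y\in B_{1/N}(0)$. So $\|(\Pi_m-\Pi_{m'})\iota(\vp)\|^2$ is bounded by a constant times the average of $\|\vp-\vp(\cdot-y)\|_\ga^2$. For $\vp=\1_IG(z-\cdot)A$, the increment falls on $G$, on $A$ or on $\1_I$. Each case gives $N^{-\ka}$: the first by \eqref{K2}, the second by \eqref{K1}, and the third by \eqref{K1} on two intervals of length $N^{-2}$.
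\end{proof}

Let $\phi$ be a smooth random field on $\R^d$ which, up to an additive constant, is bounded in every $\mathbb D^{l,p}$ uniformly in $N$. On $I$, define
\begin{equation}\label{picard}
\Phi_0=G_{t-t_0}\phi\ ,\qquad\Phi_{j+1}=\Phi_0+\ck F(\Phi_j)+\nu\int_{t_0}^tG_{t-s}\bL\Phi_j(s)\,ds\ .
\end{equation}
By induction and Lemma \ref{lem:K}, $|\Phi_j-\Phi_{j-1}|_{l,p}\lesssim\tau^{j\ka/2}$ for all $j\ge1$ and all $l,p$. Since $\cn[\Phi_j]=\nu\bL(\Phi_{j-1}-\Phi_j)+\delta((F(\Phi_{j-1})-F(\Phi_j))h)$, this gives
\begin{equation}\label{resid}
\|\cn[\Phi_j]\|_1\lesssim N^2\tau^{j\ka/2}\ .
\end{equation}
We now compare $u$ with solutions issued from constants, an idea used in the pathwise setting in \cite{ES}.

\begin{corollary}\label{cor:mom}
For every $p<\infty$, $\|u_m^\nu\|_p\prec1$ uniformly in $\nu\in(0,1]$.
\end{corollary}

\begin{proof}
Fix $\theta,B>0$. Cut $[0,T]$ at times $t_i$ into $O(N^\theta)$ intervals of length at most $N^{-\theta}$, and set $c_i=\|\psi\|_\infty+i$. On $[t_i,t_{i+1}]$, take $\phi=c_i$ in \eqref{picard}. For $j$ large, $\|\cn[\Phi_j]\|_1\lesssim N^{-B}$. Also $\|(\Phi_j-c_{i+1})_+\|_1\le\|\Phi_j-c_i\|_q^q\lesssim N^{-B}$ for $q$ large. The contraction property gives, on this interval,
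\[
\|(u(t)-c_{i+1})_+\|_1\le\|(u(t_i)-c_i)_+\|_1+CN^{-B}\ .
\]
We iterate, and argue in the same way for $-u$. This yields $\|(|u|-CN^\theta)_+\|_1\lesssim N^{\theta-B}$. As $B$ is arbitrary, interpolation with \eqref{crude} shows that $\|u\|_p\lesssim N^\theta$.
\end{proof}

\section{Expansion and convergence}\label{sec:exp}

\subsection{Main statements}

\begin{proposition}\label{prop:main}
Let $m'\le m$ be admissible at level $N$, and let $\nu,\nu'\in(0,N^{-5}]$. Then
\[
\|u_m^\nu-u_{m'}^{\nu'}\|_1\prec N^{-\ka/3}\ .
\]
\end{proposition}

The proof occupies Sections \ref{subsec:trees}--\ref{subsec:proof}. We first draw the consequence we need.

\begin{corollary}\label{cor:conv}
There is a field $u$, bounded in every $L^p(\Omega)$, such that $\|u_{m_N}^{\nu_N}-u\|_p\to0$ for all $p<\infty$. This holds for all $\nu_N\le N^{-5}$ and all sequences $m_N$ such that $m_N$ and $m_N\bar m_N$ are admissible.
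\end{corollary}

\begin{proof}
Apply the proposition to $\bar m_N\le\bar m_{2N}$, and interpolate with Corollary \ref{cor:mom}. The increments of the sequence $u_{\bar m_N}^{N^{-5}}$, $N=2^n$, then decay geometrically in every $\|\cdot\|_p$. This defines $u$. For general $m_N$, compare both $m_N$ and $\bar m_N$ with $m_N\bar m_N$.
\end{proof}

\subsection{Trees with random coefficients}\label{subsec:trees}
Consider a finite rooted tree with vertex set $V$ and root $o$, and let $i^-$ be the parent of a vertex $i$. Given deterministic functions $\vp=(\vp_i)_{i\in V}$, define recursively on $I\times\R^d$
\[
\ct(\vp)=\ck\Big(\vp_o\prod_j\ct_j(\vp)\Big)\ ,
\]
where the $\ct_j$ are the subtrees above the root. With $z_{o^-}=z$, this can be written as
\begin{equation}\label{tree}
\ct(\vp)(z)=\int_{(I\times\R^d)^V}\Xi\big((z_i)_{i\in V}\big)\prod_{i\in V}G(z_{i^-}-z_i)\,\vp_i(z_i)\,dz_i\ ,\qquad\Xi=\delta\Big(h_{z_o}\prod_j\Xi_j\Big)\ .
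\end{equation}
The variable $\Xi$ is a polynomial in the noise, with
\begin{equation}\label{Xi}
\|\Xi\|_{\mathbb D^{l,p}}\lesssim N^{2|V|}\ .
\end{equation}
We take \eqref{tree} as the \emph{definition} of $\ct(\vp)$ when the $\vp_i$ are random. One of them may be Hilbert-valued. We denote by $\sD$ the Malliavin derivative acting on $\Xi$ alone. For a fixed $t\in I$, set
\[
\langle\vp\rangle_{t,p}=\sum_{|\alpha|\le d+3}\ \sup_{t-16<s<t,\ x\in\R^d}(t-s)^{|\alpha|_\s/2}\,\|\partial^\alpha\vp(s,x)\|_{L^p}\ ,
\]
where $|\alpha|_\s$ counts time derivatives twice.

\begin{proposition}\label{prop:tree}
Let $z=(t,x)$ with $t\in I$, let $p\ge1$ and $\sum_i1/p_i<1/p$, and set $A=\prod_i\langle\vp_i\rangle_{t,p_i}$. Let $\ct'$ correspond to an admissible $m'\le m$. Then, for all $l\ge0$ and $k\in\ch$,
\begin{align}
\|\sD^l\ct(\vp)(z)\|_{L^p}&\lesssim\tau^{|V|\ka/2}A\ ,\label{T1}\\
\|\sD_k\ct(\vp)(z)\|_{L^p}&\lesssim g_k(z)\,A\ ,\qquad g_k(z):=\int_{I\times\R^d}G^a(z-z')\,|\langle h_{z'},k\rangle|\,dz'\ ,\label{T2}\\
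\|(\ct-\ct')(\vp)(z)\|_{L^p}&\lesssim N^{-\ka/3}A\ ,\label{T3}
\end{align}
where $a$ depends only on $|V|$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to deterministic coefficients.} For dyadic $r$ and $j\in\Z^d$, consider the box
\[
Q=\{(s,y):\ r^2/4<t-s<4r^2,\ |y-rj|_\infty<r\}\ ,\qquad r_Q:=r\ .
\]
Choose smooth functions $\chi_Q$, supported in $Q$, with scale-invariant derivative bounds and $\sum_Q\chi_Q^2=1$ on $\{s<t\}$. Only boxes with $r_Q^2<4\tau$ meet $I\times\R^d$. Expanding $\chi_Q\vp_i$ in a Fourier series on $Q$, we obtain
\[
\vp_i=\sum_Q\sum_{\ell\in\Z^{1+d}}\lambda^i_{Q,\ell}\,\chi_{Q,\ell}\ ,\qquad\|\lambda^i_{Q,\ell}\|_{L^{p_i}}\lesssim(1+|\ell|)^{-d-3}\langle\vp_i\rangle_{t,p_i}\ .
\]
The functions $\chi_{Q,\ell}$ are deterministic and bounded by $\1_Q$. Their $\ka$-H\"older seminorms are $\lesssim((1+|\ell|)/r_Q)^\ka$. By \eqref{tree}, the random numbers $\lambda^i_{Q,\ell}$ factor out of $\ct$. In view of H\"older's inequality, it suffices to bound $\ct(\chi)$, with $\chi=(\chi_{Q_i,\ell_i})_{i\in V}$, in every $L^q$, and then to sum over the boxes.

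\smallskip
\emph{Step 2: one choice of boxes.} Set
\[
w(Q',Q)=r_Q^\ka\,E(Q',Q)\,\1_{\{r_Q>r_{Q'}/4\}}\ ,\qquad E(Q',Q)=\exp\big(-\operatorname{dist}(Q',Q)^2/32r_Q^2\big)\ ,
\]
where the distance is spatial. We set $Q_{o^-}=\{z\}$, with radius $0$, and $w_i=w(Q_{i^-},Q_i)$. Let $z'\in Q'$ and $z''\in Q$. Then $G(z'-z'')$ vanishes unless $r_Q>r_{Q'}/4$. The time gap is at most $4r_Q^2$, so $G(z'-z'')\lesssim E(Q',Q)\,G^2(z'-z'')$. Applying \eqref{Meyer} and \eqref{K1} at each vertex, from the leaves to the root, gives
\begin{equation}\label{box}
\|\ct(\chi)(z)\|_{\mathbb D^{l,q}}\lesssim\prod_{i\in V}w_i\ .
\end{equation}

Next, $D_k\ct(\chi)$ is a sum over $i\in V$. In the $i$-th term, the operator $\ck$ at the vertex $i$ is replaced with $Y\mapsto\int G(\cdot-z')Y(z')\langle h_{z'},k\rangle dz'$. Take the integral in $z'$ outside, and use \eqref{K3} instead of \eqref{K1} along the path from $i$ to the root. This gives
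\begin{equation}\label{box2}
\|D_k\ct(\chi)(z)\|_{L^q}\lesssim\sum_{i\in V}\Big(\prod_{i'\ne i}w_{i'}\Big)\int_{I\times\R^d}\1_{Q_i}(z')\,G^a(z-z')\,|\langle h_{z'},k\rangle|\,dz'\ .
\end{equation}

Finally, Lemma \ref{lem:K} and induction show that $\|(\ct-\ct')(\chi)(z)\|_{L^q}\lesssim N^{-\ka}\prod_i((1+|\ell_i|)/r_{Q_i})^\ka$. The geometric mean of this bound and \eqref{box}, with weights $\frac13$ and $\frac23$, is at most
\begin{equation}\label{box3}
C\,N^{-\ka/3}\prod_{i\in V}(1+|\ell_i|)^{1/3}\,r_{Q_i}^{-\ka/3}\,w_i^{2/3}\ .
\end{equation}

\smallskip
\emph{Step 3: summation.} For each radius $r>r_{Q'}/4$, the sum of $E(Q',Q)^{2/3}$ over the boxes $Q$ of radius $r$ is bounded. Therefore, uniformly in $Q'$,
\[
\sum_Qw(Q',Q)\lesssim\tau^{\ka/2}\ ,\qquad\sum_Qr_Q^{-\ka/3}w(Q',Q)^{2/3}\lesssim1\ ,\qquad\sum_Q\1_Q\lesssim1\ .
\]
Sum \eqref{box}--\eqref{box3} over the boxes, starting from the leaves. The sums over the $\ell_i$ converge by Step 1.
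\end{proof}

\subsection{The expansion}
Fix $\ep>0$. From now on $N$ is large, and $I$ is one of $O(N^\ep)$ intervals of length $\tau\le N^{-\ep}$ that partition $[0,T]$. Fix an integer $M\ge10/(\ep\ka)$, so that $\tau^{M\ka/2}\le N^{-5}$, and set
\[
\si=N^{-4M-100}\ ,\qquad\nu=\si N^{-2M-10}\ ,\qquad\cp=G_\si\,e^{\si\bL}\ .
\]
A field $r$ is \emph{negligible} if $\|r\|_1\prec N^{-1}$. We write $\approx$ for equality up to a negligible field.

Given a deterministic function $y$, define $\cz_j[y]$ and $\mathcal F_j[y]$ by the identities of formal power series
\[
\sum_{j\ge0}\beta^j\mathcal F_j=\sum_{i\ge0}\frac{F^{(i)}(y)}{i!}\Big(\sum_{j\ge1}\beta^j\cz_j\Big)^i\ ,\qquad\cz_{j+1}=\ck\mathcal F_j\ .
\]
Each $\cz_j$ is a linear combination of trees with $j$ vertices, whose coefficients have the form $F^{(i)}(y)$. Set $\cz=\cz_1+\dots+\cz_M$ and $\cR=F(y+\cz)-\sum_{j<M}\mathcal F_j$. Then
\begin{equation}\label{LZ}
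\cl\cz=F(y+\cz)\,\xi_m-F'(y+\cz)\,D_h\cz-\delta(\cR h)\ .
\end{equation}
By Taylor's formula, $\cR$ is a finite sum of products of trees with at least $M$ vertices in total. Each product is multiplied by a derivative of $F$ at $y$, or by an average of such derivatives between $y$ and $y+\cz$.

Now let $b$ be a smooth random field on $I\times\R^d$. To each $t\in I$ we attach the background
\[
y^t(s,\cdot)=G_{t-s}\,b(t,\cdot)\ ,\qquad s\le t\ .
\]
For a functional $\mathcal A[y]$ as above, $\mathcal A\{b\}(t,x)$ denotes $\mathcal A[y](t,x)$ evaluated at $y=y^t$ through \eqref{tree}. We write $d\mathcal A\,\dot b$ for its derivative with respect to $b$ in the direction $\dot b$, and
\[
Z=\cz\{b\}\ ,\qquad Z_k=(\sD_k\cz)\{b\}\ ,\qquad Z_{hk}=(\sD_h\sD_k\cz)\{b\}\ .
\]
We have $y^t(t)=b(t)$ and $\partial_ty^t(s)=G_{t-s}\cl^+b(t)$. So, for $\mathcal A=\cz$ or $\sD_k\cz$, the chain rule gives
\begin{equation}\label{chain}
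\cl(\mathcal A\{b\})=(\cl\mathcal A)\{b\}+d\mathcal A\,\cl^+b\ ,\qquad D_{k'}(\mathcal A\{b\})=(\sD_{k'}\mathcal A)\{b\}+d\mathcal A\,D_{k'}b\ .
\end{equation}

Assume that $\|b\|_p\prec1$ for all $p$. The usual bounds on derivatives of the heat kernel give $\langle F^{(i)}(y^t)\rangle_{t,p}\prec1$. They also give $\langle F^{(i)}(y^t)\,G_{t-\cdot}\dot b(t)\rangle_{t,p}\prec\|\dot b(t)\|_{p'}$ for $p'>p$. Proposition \ref{prop:tree} then yields, for $1\le p<p'<\infty$ and $l\ge0$,
\begin{align}
\|(\sD^l\cz)\{b\}\|_p&\prec\tau^{\ka/2}\ ,&\|d\cz\,\dot b\,(t)\|_p&\prec\tau^{\ka/2}\|\dot b(t)\|_{p'}\ ,\label{Z1}\\
\|Z_k(z)\|_{L^p}&\prec g_k(z)\ ,&\|d(\sD_k\cz)\,\dot b\,(z)\|_{L^p}&\prec g_k(z)\|\dot b(t)\|_{p'}\ ,\label{Z2}\\
\|(\cz-\cz')\{b\}\|_p&\prec N^{-\ka/3}\ ,&\|d(\cz-\cz')\,\dot b\,(t)\|_p&\prec N^{-\ka/3}\|\dot b(t)\|_{p'}\ ,\label{Z3}
\end{align}
as well as
\begin{equation}\label{Rsmall}
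\|(\sD^l\cR)\{b\}\|_p\prec N^{-5}\ .
\end{equation}
The bilinear analogue of \eqref{Z1} holds for $d^2\cz$.

We shall use these bounds with $p=1$, through the following remark. If $\|A(t)\|_2\le N^C$, then interpolation shows that for every $\theta>0$ there is $p'>1$ with
\begin{equation}\label{interp}
\|A(t)\|_{p'}\le N^\theta\big(1+\|A(t)\|_1\big)\ .
\end{equation}
Thus, as far as $\prec$ is concerned, $\|\dot b(t)\|_{p'}$ can be replaced with $1+\|\dot b(t)\|_1$. All the fields to which we apply this are polynomially bounded in $L^2$, by \eqref{crude} and the next lemma.

\begin{lemma}\label{lem:dec}
On $I\times\R^d$, one can write $u_m^\nu=v+\cz\{b\}$, where $v$ and $b$ are smooth functions of the noise $\xi_m$ with the following properties for all $p<\infty$:

\noindent
$(a)$ $\|b\|_p\prec1$, $\|D^lb\|_p\prec\si^{-l/2}$, $\|\Delta b\|_p\prec\si^{-1}$, and $\|\partial_tb\|_p\prec N^C$;

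\noindent
$(b)$ $e:=\cp v-b$ satisfies $\|e\|_p+\|De\|_p+\|\cl^+e\|_p\prec N^{-10}$;

\noindent
$(c)$ $\|v-b\|_2\prec N^{-10}$.
\end{lemma}

\begin{proof}
Set $b_0=0$, $v_j=u-\cz\{b_j\}$ and $b_{j+1}=\cp v_j$. By Corollary \ref{cor:mom}, \eqref{Z1} and induction, $\|v_j\|_p\prec1$. The smoothing properties of $\cp$ give the first three bounds of $(a)$ for every $b_j$. For $j\ge1$, the difference $e_j=b_{j+1}-b_j$ satisfies
\begin{equation}\label{ej}
e_j=-\cp\int_0^1d\cz\{b_{j-1}+se_{j-1}\}\,e_{j-1}\,ds\ .
\end{equation}
By \eqref{Z1}, $e_j$ is the image under $\cp$ of a field of size $\prec\tau^{j\ka/2}$ in every $L^p$. So $e_j$, $De_j$ and $\nabla^2e_j$ are $\prec\si^{-1}\tau^{j\ka/2}$.

We claim that $\|\partial_te_j\|_p\prec N^C\tau^{j\ka/2}$, with $C$ independent of $j$. For $j=0$, this follows from the equation of $u$, from \eqref{Xi}, and from the smoothing by $\cp$. Now differentiate \eqref{ej} in time. When the derivative falls on $e_{j-1}$ or on $b_{j-1}+se_{j-1}$, the induction hypothesis and \eqref{Z1}, or its bilinear analogue, give $N^C\tau^{j\ka/2}$. Otherwise it falls on the point at which a tree is evaluated, or on $G_{t-s}$. Using $\partial_t\ck A=\Delta\ck A+\delta(Ah)$ and \eqref{tree}, it then becomes at most two spatial derivatives of the coefficients and of $\Xi$, or an extra Skorohod integral. This gives $N^{C'}\tau^{(j-1)\ka/2}$, where $C'$ depends only on $M$. The claim follows if $C\ge C'+1$.

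Take $b=b_j$ and $v=v_j$, with $j$ fixed and large. Then $e=e_j$, and $(a)$ and $(b)$ hold.

By \eqref{crude}, \eqref{chain}, \eqref{Z1} and \eqref{interp}, we have $\|Dv_j\|_1\prec N^2+\tau^{\ka/2}\|Dv_{j-1}\|_1$. Hence $\|Dv\|_1\prec N^2$. Differentiating the kernel at the root in \eqref{tree} gives $\|\nabla v\|_1\lesssim N^5+N^{2M}$. So, by \eqref{OU},
\[
\|v-\cp v\|_1\lesssim\sqrt\si\,(\|Dv\|_1+\|\nabla v\|_1)\prec N^{-45}\ .
\]
Interpolation with $\|v-\cp v\|_4\prec1$ gives $\|v-\cp v\|_2\prec N^{-15}$, and $(c)$ follows from $(b)$.
\end{proof}

\begin{lemma}\label{lem:N}
Let $v,b$ be smooth fields satisfying $(a)$ and $(c)$, and let $w=v+\cz\{b\}$. Then
\begin{equation}\label{N}
\cn[w]\approx\cl_\nu v+F'(w)\big(D_hv+d\cz\,D_hb\big)+d\cz\,\cl^+b\ .
\end{equation}
\end{lemma}

\begin{proof}
Set $S=b+Z$. By \eqref{LZ}, \eqref{chain} and \eqref{Rsmall},
\[
\cl Z\approx F(S)\,\xi_m-F'(S)\,Z_h+d\cz\,\cl^+b\ .
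\]
On the other hand, $\delta(F(w)h)=F(w)\xi_m-F'(w)(D_hv+Z_h+d\cz\,D_hb)$. We may replace $S$ with $w$, because $\|w-S\|_2\prec N^{-10}$ while $\xi_m$ and $Z_h$ are $\prec N^2$ in $L^2$. Finally, $\nu\bL Z$ is negligible, since $\|Z\|_{\mathbb D^{2,2}}\prec N^{2M}\si^{-1}$ by \eqref{Xi} and $(a)$.
\end{proof}

\subsection{Estimate of the remainder}
Let $u=u_m^\nu=v+Z$ be the decomposition of Lemma \ref{lem:dec}. For $k\in\ch$ and $t\in I$, set
\begin{gather*}
q_k=D_ku-Z_k=D_kv+d\cz\,D_kb\ ,\\
\Lambda(t)=1+\sup_{z_0\in\R^{1+d}}\|q_{h_{z_0}}(t)\|_1\ ,\qquad\Gamma(t)=1+\|\cl^+b(t)\|_1\ .
\end{gather*}
The bound \eqref{BV} only controls $D_hu$ by a power of $N$. The next result shows that this divergence is carried by $Z_h$.

\begin{proposition}\label{prop:rem}
One has $\int_I(\Lambda+\Gamma)\,dt\prec1$. Moreover, $\|D_kb(t)\|_1\lesssim\Lambda(t)$ for every $k=h_{z_0}$.
\end{proposition}

\begin{proof}
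Fix $k=h_{z_0}$. By $(b)$, $\|D_kb(t)\|_1\le\|D_kv(t)\|_1+1$. By \eqref{Z1} and \eqref{interp}, $\|D_kv(t)\|_1\le\Lambda(t)+\frac12(1+\|D_kb(t)\|_1)$ for $N$ large. This proves the second assertion.

\smallskip
\emph{Step 1: $\Gamma$ in terms of $\Lambda$.} Since $\cn[u]=0$, Lemma \ref{lem:N} gives $\cl_\nu v\approx-F'(u)q_h-d\cz\,\cl^+b$. Hence
\[
\|\cl_\nu v(t)\|_1\prec\Lambda(t)+\tau^{\ka/2}\,\Gamma(t)\ .
\]
By $(b)$ and the choice of $\nu$, we have $\cl^+b\approx\cp\cl_\nu v+2\Delta\cp v$. As $v(t_0)=u(t_0)$, Duhamel's formula for $\cl_\nu$ gives
\[
\|\Delta\cp v(t)\|_1\lesssim\frac{\|u(t_0)\|_1}{t-t_0+\si}+\int_{t_0}^t\frac{\|\cl_\nu v(s)\|_1}{t-s+\si}\,ds\ .
\]
Integration in $t$ costs a factor $\log(1/\si)\prec1$. Therefore
\begin{equation}\label{Gam}
\int_I\Gamma\prec1+\int_I\Lambda+\tau^{\ka/2}\int_I\Gamma\ .
\end{equation}

\smallskip
\emph{Step 2: the equation of $q_k$.} Apply $D_k$ to \eqref{LZ} for deterministic $y$, and use \eqref{chain}. The term containing $\cR$ is negligible by \eqref{Rsmall}. We replace $b+Z$ with $u$ by means of $(c)$, all the other factors being $\prec N^4$ in $L^2$. The field $\nu\bL Z_k$ is negligible as in Lemma \ref{lem:N}. We get
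\[
\cl_\nu Z_k\approx F(u)\langle h,k\rangle+F'(u)Z_k\,\xi_m-F''(u)Z_hZ_k-F'(u)Z_{hk}+d(\sD_k\cz)\,\cl^+b\ .
\]
On the other hand, by \eqref{chain},
\[
\delta\big(F'(u)Z_kh\big)=F'(u)Z_k\,\xi_m-F''(u)\,D_hu\,Z_k-F'(u)\big(Z_{hk}+d(\sD_k\cz)\,D_hb\big)\ .
\]
Subtract from \eqref{Du}, in which $\nu D_ku$ is negligible by \eqref{crude}. We obtain $\cl_\nu q_k=\delta(F'(u)q_kh)+r$, with
\[
r\approx-F''(u)\,q_h\,Z_k-d(\sD_k\cz)\,\cl^+b-F'(u)\,d(\sD_k\cz)\,D_hb\ .
\]
By \eqref{Z2}, \eqref{interp} and the second assertion, for $z=(s,x)$,
\begin{equation}\label{rbound}
\E|r(z)|\prec g_k(z)\,(\Lambda+\Gamma)(s)+N^{-1}\ .
\end{equation}

\smallskip
\emph{Step 3: $\Lambda$ in terms of $\Lambda+\Gamma$.} We have $q_k(t_0)=D_ku(t_0)$ and $\langle h_{z'},k\rangle=\ga_m(z'-z_0)$. The semigroup property, \eqref{BV} and \eqref{K4} give
\[
G_{t-t_0}\E|q_k(t_0)|\prec(t-t_0)^{\ka-1}\ ,\qquad G_{t-s}\,g_k(s,\cdot)\prec(t-s)^{\ka-1}\ ,
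\]
uniformly in $x$ and $z_0$. So Lemma \ref{lem:kato} and \eqref{rbound} yield
\[
\Lambda(t)\prec(t-t_0)^{\ka-1}+\int_{t_0}^t(t-s)^{\ka-1}(\Lambda+\Gamma)(s)\,ds\ .
\]
Hence $\int_I\Lambda\prec\tau^\ka(1+\int_I(\Lambda+\Gamma))$. Together with \eqref{Gam}, this gives
\[
\int_I(\Lambda+\Gamma)\prec1+\tau^{\ka/2}\int_I(\Lambda+\Gamma)\ .
\]
The integral is finite and $\tau\le N^{-\ep}$, so the last term can be absorbed.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{subsec:proof}
By Lemma \ref{lem:visc}, changing the viscosities within $(0,N^{-5}]$ costs $O(N^{-1/2})$. We may therefore assume that both are equal to the $\nu$ fixed above. Write $u=u_m^\nu$ and $u'=u_{m'}^\nu$, and mark with a prime the objects attached to $m'$.

On $I$, decompose $u'=v+\cz'\{b\}$ by Lemma \ref{lem:dec}. Let $q$, $\Lambda$ and $\Gamma$ refer to this decomposition, and set
\[
\widetilde u=v+\cz\{b\}\ .
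\]
Then $\widetilde u(t_0)=u'(t_0)$, and $\|\widetilde u-u'\|_p\prec N^{-\ka/3}$ for all $p$ by \eqref{Z3}.

Since $m'\le m$, the vector $h_z-h_z'$ is orthogonal to the range of $\Pi_{m'}$. The fields $v$ and $b$ depend only on $\xi_{m'}$, so $D_hv=D_{h'}v$ and $D_hb=D_{h'}b$. Apply Lemma \ref{lem:N} to $\widetilde u$ with the cut-off $m$, and to $u'$ with the cut-off $m'$. As $\cn'[u']=0$, subtraction gives
\[
\cn[\widetilde u]\approx\big(F'(\widetilde u)-F'(u')\big)\,q_{h'}+F'(\widetilde u)\,d(\cz-\cz')\,D_{h'}b+d(\cz-\cz')\,\cl^+b\ .
\]
By \eqref{Z3} and \eqref{interp}, $\|\cn[\widetilde u](t)\|_1\prec N^{-\ka/3}(\Lambda+\Gamma)(t)$. The contraction property for $u-\widetilde u$ and Proposition \ref{prop:rem} now show that, for every $\theta>0$,
\[
\sup_{t\in I}\|u(t)-u'(t)\|_1\le\|u(t_0)-u'(t_0)\|_1+C_\theta N^{\theta-\ka/3}\ .
\]
The first term on the right carries the constant $1$, so the errors add up over the $O(N^\ep)$ intervals. Since $\ep$ and $\theta$ are arbitrary, the proof is complete.\qed

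\section{Identification of the limit}\label{sec:id}

We now prove Theorem \ref{main}. Let $u$ be the field of Corollary \ref{cor:conv}, and let $u_N=u_{\bar m_N}^\nu$ with $\nu=N^{-5}$. The projections $\Pi_N=\Pi_{\bar m_N}$ converge strongly to the identity. For $z=(t,x)$, write $G_z=\1_{[0,t]}G(z-\cdot)$.

\subsection{Proof of point (ii)}
Let $\ch_t$ be the closure of $\iota(C_c^\infty((0,t)\times\R^d))$, and let $k\perp\ch_t$. Let $\varsigma(z')$ be the sign of $\langle h_{z'},k\rangle$. Since $\iota(\varsigma G_z)\in\ch_t$, the bounds \eqref{BV} and \eqref{K1} give
\[
\E|D_ku_N(z)|\lesssim\langle\iota(\varsigma G_z),\Pi_Nk-k\rangle\lesssim\|\Pi_Nk-k\|\longrightarrow0\ .
\]
Hence $\E[u(z)\,\delta(Xk)]=0$ for all bounded smooth cylindrical $X$, and by density for all $X\in\mathbb D^{1,2}$. So the contraction of every chaos kernel of $u(z)$ with $k$ vanishes, and the kernels belong to tensor powers of $\ch_t$. Thus $u(z)$ is a function of the restriction of $\xi$ to $[0,t]\times\R^d$.

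For a smooth cylindrical variable $X$, the equation of $u_N$ gives
\[
\E\big[(u_N(z)-G_t\psi(x))X\big]=\nu\int G_z(z')\,\E[u_N(z')\bL X]\,dz'+\E\big\langle\iota(G_zF(u_N)),\Pi_NDX\big\rangle\ .
\]
The first term on the right tends to $0$. By Minkowski's inequality, $\iota(G_zF(u_N))$ tends to $\iota(G_zF(u))$ in $L^2(\Omega;\ch)$. The limiting identity is the duality relation that defines \eqref{mild}.

\subsection{Proof of point (i)}
Let $m$ be the cut-off for which $\xi_m$ has the law of $\xi^n$. By Lemma \ref{lem:exist}, $(u^{n,\nu_n},\xi^n)$ has the same law as $(u_m^{\nu_n},\xi_m)$. Fix $p$, and let $f$ be a bounded Lipschitz function of finitely many evaluations of the noise. Then
\[
\|u^{n,\nu_n}(z)-f(\xi^n)\|_{L^p}=\|u_m^{\nu_n}(z)-f(\xi_m)\|_{L^p}\ .
\]
Both $f(\xi^n)$ and $f(\xi_m)$ tend to $f(\xi)$. By Corollary \ref{cor:conv},
\[
\limsup_n\|u^{n,\nu_n}(z)-u(z)\|_{L^p}\le2\,\|u(z)-f(\xi)\|_{L^p}\ .
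\]
Since $u(z)$ is a function of $\xi$, the right-hand side can be made arbitrarily small.

It remains to see that the convergence is uniform in $z$. Translating the noise by $x$ preserves its law, and reduces the point $(t,x)$ to $(t,0)$ with data $F(x+\cdot,\cdot)$ and $\psi(x+\cdot)$. These translates form a relatively compact family for the locally uniform convergence of all derivatives, and all our estimates are uniform over its closure. For fixed $N$, the variable $u_N(t,0)\in L^p(\Omega)$ depends continuously on $t$ and on the data in this topology, by \eqref{mildnu} and Gronwall's lemma. So the same is true of the uniform limit $u(t,0)$. The translated variables $u(t,x)$ thus form a relatively compact subset of $L^p(\Omega)$, and finitely many functions $f$ suffice in the argument above.

\subsection{Proof of points (iii) and (iv)}
The inequality in $(iii)$ holds for $u_N$ by the contraction property, and passes to the limit. For $\psi\in L^\infty$, take smooth $\psi_j\to\psi$ almost everywhere, with $\|\psi_j\|_\infty\le\|\psi\|_\infty$. For $t>0$, the corresponding solutions form a Cauchy sequence in $L^1(\Omega)$. They lie between the solutions issued from $\pm\|\psi\|_\infty$, so they converge in every $L^p(\Omega)$. As $\delta$ is closed, the limit satisfies \eqref{mild}.

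If $\xi$ is white in time, the Skorohod integral of an adapted integrand is its It\^o integral \cite{Nu}. So $u$ is the unique It\^o solution \cite{Da}.

Finally, let $\bar u$ be a mild solution that is bounded in every $\mathbb D^{l,p}$, with $\psi\in C_b^\infty$. By Lemma \ref{lem:K} with $m\equiv1$, it is $\ka$-H\"older in all these norms. Cut $[0,T]$ into $O(N^{\ka/2})$ intervals of length $\tau\le N^{-\ka/2}$. On each of them, $\bar u=G_{t-t_0}\bar u(t_0)+\ck_1F(\bar u)$, where $\ck_1$ is the operator $\ck$ for $m\equiv1$. Use \eqref{picard} with the cut-off $\bar m_N$ and $\phi=G_{N^{-2}}\bar u(t_0)$. Lemma \ref{lem:K} and induction give
\[
|\Phi_j-\bar u|_{l,p}\lesssim N^{-\ka}+\tau^{j\ka/2}\ .
\]
For $j$ large, \eqref{resid} and the contraction property then give, on the interval,
\[
\|u_N(t)-\bar u(t)\|_1\le\|u_N(t_0)-\bar u(t_0)\|_1+CN^{-\ka}\ .
\]
Summing over the intervals, we find $\|u_N-\bar u\|_1\lesssim N^{-\ka/2}$. Hence $\bar u=u$.\qed

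\section{Appendix: proof of Lemma \ref{lem:ker}}

\subsection{Cut-offs}
For bounded $r$, \eqref{H} gives
\begin{equation}\label{ball}
\|\1_{B_r(z)}\|_\ga^2\le|B_r|\,\ga(B_{2r}(0))\lesssim r^{2d+2\ka}\ .
\end{equation}
By the Cauchy--Schwarz inequality, $|B_r|\,\ga(B_r(z))\le\|\1_{B_{2r}(z)}\|_\ga\|\1_{B_r(0)}\|_\ga$. So \eqref{H} holds for balls with any centre. The same bound then holds for the convolution of $\ga$ with a probability measure. This proves the last admissibility condition for $\bar m_N$ and for $m=|\widehat{\rho_n}|^2$. It also shows that this condition is preserved under multiplication by $\bar m_N$.

For the Fourier cut-off of a sheet, $\ga_m$ is a product of functions $\int_{-R}^R|\lambda|^{1-2H}e^{\imath\lambda x}d\lambda$, with $R\in\{N,N^2\}$. As $H\ge\frac12$, each of them is $\lesssim\min(R^{2-2H},|x|^{2H-2})$. Its absolute integral over an interval of length $r$ is therefore $\lesssim r^{2H-1}\log R$, as required. The first two admissibility conditions are immediate in all cases.

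Applying \eqref{ball} with $r=c/R$ gives $\mu(|\eta|_\s\le R)\lesssim R^{4-2\ka}$ for $R\ge1$. With the decay of $m$, this proves the bounds on $h_z$ and $\nabla h_z$.

\subsection{Kernels}
On the strip $r^2/4\le t\le r^2$, we have
\begin{equation}\label{strip}
G^a\lesssim r^{-d}\sum_{j\in\Z^d}e^{-c|j|^2}\,\1_{B_{Cr}(0,rj)}\ .
\end{equation}
By \eqref{ball}, this strip contributes $r^\ka$ to the norm $\|\cdot\|_\ga$. Summing over dyadic $r$ proves \eqref{K1} when $J$ has the time of $z$ as an endpoint. In general, the semigroup property writes the function as an average of functions of that type.

For \eqref{K2}, set $\ell=|z-z'|_\s$. We may assume $\ell\le1$, by \eqref{K1}. The strips with $r\le4\ell$ contribute $\ell^\ka$. On the others, the difference satisfies \eqref{strip} with an additional factor $\ell/r$, and $\sum_{r>4\ell}\ell\,r^{\ka-1}\lesssim\ell^\ka$.

For \eqref{K3}, split each Gaussian exponent into two halves. This gives, for every space-time point $y$,
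\[
G^a(z-y)\,G^a(y-z')\lesssim e^{-\frac{|x-x'|^2}{8a(t-t')}}\,G^{2a}(z-y)\,G^{2a}(y-z')\ .
\]
One of the last two factors is $\lesssim(t-t')^{-d/2}$. So the left-hand side is $\lesssim G^{2a}(z-z')\big(G^{2a}(z-y)+G^{2a}(y-z')\big)$, and \eqref{K1} applies.

Finally, by \eqref{strip} and admissibility, the strip of scale $r$ contributes $\prec r^{2\ka-2}$ to \eqref{K4}. Since $\ka<1$, the sum over dyadic $r\ge\sqrt s$ is $\prec s^{\ka-1}$.\qed

\end{document}
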